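\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Girsanov densities of the Airy$_\beta$ line ensemble]
{The Airy$_\beta$ line ensemble: Gibbs property and sharp integrability of Girsanov densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Dyson Brownian motion, Airy line ensemble, singular monotone drift, Girsanov theorem, Hardy inequality.}
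\subjclass{Primary 60B20; Secondary 60G30, 60H10, 60K35.}

\begin{abstract}
We compare the Airy$_\beta$ line ensemble, the edge limit of Dyson Brownian motion, with independent Brownian motions. For $\beta\ge1$ we prove that its curves never meet and satisfy a Gibbs property. The increments of the top $k\ge2$ curves on a compact interval have a law equivalent to Wiener measure if $\beta\ge1$, and absolute continuity fails if $\beta<1$. The density is bounded for $\beta\ge2$, and for $1\le\beta<2$ it belongs to $L^p$ exactly when $p\beta(2-\beta)\le1$. The top curve alone has a bounded density if and only if $\beta\ge1+1/\sqrt2$. This extends theorems of Corwin--Hammond and Dauvergne for $\beta=2$ to the full range of $\beta$ in which they hold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\beta>0$ and let $B_1,\dots,B_N$ be independent standard Brownian motions. This paper concerns the largest coordinates, as $N\to\infty$, of the stationary solution $X_1\ge\dots\ge X_N$ to
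\begin{equation}\label{e.DBM}
dX_i=\beta\Big(\sum_{j\ne i}\frac1{X_i-X_j}-N^{1/3}-\frac{X_i}{2N^{1/3}}\Big)dt+\sqrt2\,dB_i .
\end{equation}
This is Dyson Brownian motion seen from the edge of the spectrum. It is an Ornstein--Uhlenbeck process perturbed by a singular monotone drift. Its limit $\cA=(\cA_1,\cA_2,\dots)$ is the \emph{Airy$_\beta$ line ensemble}, constructed for general $\beta$ by Landon ($\beta\ge1$), Gorin--Xu--Zhang and Huang--Zhang \cite{Landon,GXZ,HZ}. The variable $\cA_1(0)$ has the Tracy--Widom$_\beta$ law.

The problem we solve is to decide when the curves of $\cA$ have a joint density with respect to Wiener measure, and how integrable this density is. For $\beta=2$ the problem has a long history. Corwin and Hammond \cite{CH} proved the Brownian Gibbs property, and with it absolute continuity. Calvert, Hammond and Hegde \cite{CHH} showed that the density of a single curve is in every $L^p$, $p<\infty$. Dauvergne \cite{D} proved that the joint density of the top curves of the parabolic ensemble is positive and bounded. These comparisons are basic tools in the study of the KPZ universality class, see for example \cite{SV,TS}.

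All three proofs use the fact that for $\beta=2$ the particles interact only by avoiding each other. For other $\beta$ there is also an inverse-square potential of infinite range, which is attractive when $\beta<2$, and less is known. Landon \cite{Landon} showed that small increments are close to Brownian ones for $\beta\ge1$. Huang and Zhang \cite{HZ} proved H\"older regularity, and Wu \cite{Wu} obtained sharp modulus of continuity estimates for $\beta\ge2$. For $\beta=1,2,4$, Osada and Tanemura \cite{OT} solved infinite systems of stochastic equations associated with the Airy point fields, to which a local Girsanov transform applies. To our knowledge, absolute continuity has been open for general $\beta$, and no $L^p$ bound with $p>1$ was known for any $\beta\ne2$.

Our main results are the Gibbs property for $\beta\ge1$ (Theorem~\ref{t.Gibbs}), the exact range of $\beta$ and $p$ for which the joint density exists and is in $L^p$ (Theorem~\ref{t.joint}), and the exact range of $\beta$ for which the top curve has a bounded density (Theorem~\ref{t.top}). The last threshold is $1+1/\sqrt2$. Thus the top curve has a bounded density in the unitary and symplectic cases, but not in the orthogonal case.

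The strategy comes from the work of Gordina, R\"ockner and Teplyaev \cite{GRT} on Ornstein--Uhlenbeck processes with singular monotone drifts. They do not apply Girsanov's theorem to the limiting equation. They bound the densities of approximating equations up to stopping times, control these times by \emph{a priori} estimates that do not depend on the approximation, and read off the integrability of the limiting density from the two bounds. Their hypothesis that the drift is bounded on balls fails for \eqref{e.DBM}, so we need different \emph{a priori} estimates. These are two Hardy inequalities with optimal constants and with remainders independent of $N$.

Several other ingredients are borrowed. The passage from \eqref{e.DBM} to the Calogero Hamiltonian is classical \cite{Spohn}. So is the proof of Hardy inequalities by positive supersolutions; see \cite{HHLT} for many-particle versions. The identity \eqref{e.loop} is a form of the loop equation, whose dynamical version underlies \cite{HZ}. Log-concavity was applied to these ensembles, on path space, in \cite{Wu}.

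Section~\ref{s.main} states the results and Section~\ref{s.prelim} collects preliminary facts. The Hardy inequalities are proved in Section~\ref{s.Hardy} and applied to Girsanov densities in Section~\ref{s.Girsanov}. Section~\ref{s.sharp} shows that the thresholds cannot be improved.

\section{Setting and main results}\label{s.main}

\subsection{Setting and known facts}
Put
\[
\omega=\tfrac12N^{-1/3},\qquad q(y)=N^{1/3}+\omega y,\qquad v(y)=q(y)^2-N^{2/3}=y+\omega^2y^2 .
\]
Then $\frac12\le v'(y)\le\frac32$ for $|y|\le N^{2/3}$. We use systems of $n\le N$ particles in the same external field $q$. On $\DD_n=\{x\in\R^n:x_1>\dots>x_n\}$ let $m_n=\Psi_n^2\,dx$ be the probability measure with $\Psi_n>0$ and
\[
\Psi_n(x)^2\propto\prod_{i<j}(x_i-x_j)^\beta\prod_ie^{-\beta q(x_i)^2/(2\omega)} .
\]
We extend $\Psi_n$ by zero and set
\[
L_n=\Delta+\beta\sum_i\Big(\sum_{j\ne i}\frac1{x_i-x_j}-q(x_i)\Big)\partial_i,
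\qquad \cE_n(F)=\int|\nabla F|^2dm_n .
\]
We rely on the following known results.
\begin{enumerate}
\item[(F1)] For every $\beta>0$ the stochastic equation with generator $L_n$ has a unique strong solution in $\overline{\DD}_n$, with locally integrable drift and no boundary term. For $\beta\ge1$ it stays in $\DD_n$ \cite{CL}. It is the $m_n$-reversible diffusion with Dirichlet form $\cE_n$, whose domain contains the bounded Lipschitz functions; see \cite{ASZ}.
\item[(F2)] Let $X=X^N$ be the stationary solution to \eqref{e.DBM}, indexed by $t\in\R$. For each $k$, $(X_1,\dots,X_k)$ converges in law, locally uniformly in time, to $(\cA_1,\dots,\cA_k)$ \cite{GXZ,HZ}. Our time variable differs from theirs by a constant factor.
\item[(F3)] The points $\cA_i(0)$ are a.s.\ distinct, and $\PP(\cA_1(0)<-a)>0$ for all $a$ \cite{RRV}.
\end{enumerate}

\begin{nota}
Reference Brownian motions and bridges have variance $2$ per unit time. We write $\mu_{k,T}$ for the law of $k$ independent Brownian motions on $[0,T]$ started at $0$, and $\WW_k$ for the corresponding $\sigma$-finite measure with starting point distributed by Lebesgue measure. The law of $(\cA_i-\cA_i(0))_{i\le k}$ on $[0,T]$ is $\nu_{k,T}$. For a finite or infinite decreasing sequence $x$ let
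\[
J_k(x)=\sum_{i\le k}\sum_{j>i}\frac1{(x_i-x_j)^2},\qquad
G_k(x)=\sum_{j>k}\frac1{(1+x_k-x_j)^2},\qquad
c_\beta=\frac{\beta(\beta-2)}2 .
\]
Constants $C$ depend only on $\beta$ and $k$, unless we say otherwise.
\end{nota}

\subsection{Girsanov densities and their properties}
For $g\in C([0,T];\R^k)$ define
\begin{equation}\label{e.weight}
w(g)=\exp\Big(-\int_0^T\Big[c_\beta J_k\big(g(t),\cA_{k+1}(t),\cA_{k+2}(t),\dots\big)+\frac{\beta^2}4\sum_{i\le k}g_i(t)\Big]dt\Big)
\end{equation}
if $g_1>\dots>g_k>\cA_{k+1}$ on $[0,T]$, and $w(g)=0$ otherwise.

\begin{thm}[Gibbs property]\label{t.Gibbs}
Let $\beta\ge1$, $k\ge1$ and $T>0$. Almost surely $\cA_1(t)>\cA_2(t)>\cdots$ for all $t$, and the integral in \eqref{e.weight} converges for every $g$ ordered as above. Condition on the curves $\cA_j$, $j>k$, and on $\cA_1,\dots,\cA_k$ outside $(0,T)$. Then $(\cA_1,\dots,\cA_k)$ on $[0,T]$ has a density proportional to $w$ with respect to $k$ independent Brownian bridges with the same endpoints.
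\end{thm}

\begin{thm}[Joint densities]\label{t.joint}
Let $k\ge2$ and $T>0$.
\begin{enumerate}
\item[(i)] If $\beta\ge1$, then $\nu_{k,T}$ and $\mu_{k,T}$ are equivalent. Write $\rho_{k,T}=d\nu_{k,T}/d\mu_{k,T}$.
\item[(ii)] If $\beta\ge2$, then $\rho_{k,T}\le e^{CT}$.
\item[(iii)] If $1\le\beta<2$, then $\rho_{k,T}\in L^p(\mu_{k,T})$ if and only if
\[
p\le p_\beta:=\frac1{\beta(2-\beta)},
\]
and $\|\rho_{k,T}\|_{L^{p_\beta}}\le e^{CT}$.
\item[(iv)] If $\beta<1$, then $\nu_{k,T}$ is not absolutely continuous with respect to $\mu_{k,T}$.
\end{enumerate}
\end{thm}

By taking marginals, the equivalence and the upper bounds hold for each single curve. For the top curve more is true. Let $\osc f=\max_{[0,T]}f-\min_{[0,T]}f$.

\begin{thm}[The top curve]\label{t.top}
Let $\beta>0$, $T>0$ and $\beta_*=1+1/\sqrt2$. Then $\nu_{1,T}$ has a bounded density with respect to $\mu_{1,T}$ if and only if $\beta\ge\beta_*$, and in that case the density is at most $e^{CT}$. For $\beta<\beta_*$,
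\begin{equation}\label{e.ball}
\liminf_{\varepsilon\to0}\varepsilon^2\log\PP(\osc\cA_1\le\varepsilon)>-\pi^2T .
\end{equation}
\end{thm}

The thresholds have a simple origin. The gap between two free curves has generator $2\partial^2$, which can support an attraction $r^{-2}/2$. This gives the condition $p|c_\beta|\le\frac12$. If the path of one curve is prescribed, only its neighbor moves. The generator is then $\partial^2$, and the condition becomes $c_\beta\ge-\frac14$.

\begin{rem}
Our ensemble is stationary, while \cite{D} treats $\cA_i(t)-t^2$ for $\beta=2$. Remark~1.5 in the arXiv version of \cite{D} says that boundedness fails for the stationary ensemble. However, Theorem~1.1 of that paper implies boundedness in this case too, in agreement with our result. Indeed, it bounds the parabolic density at $f$ by $C_T\exp(-\frac13\sum_i(f_i(T)-\min f_i)^{3/2})$. Adding $t^2$ introduces the Cameron--Martin factor $C'_T\exp(\sum_i\int_0^T(f_i(T)-f_i(t))dt)$, and the product is bounded.
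\end{rem}

\begin{rem}
For the top curve alone we do not determine the best exponent $p$ when $1\le\beta<\beta_*$, or whether a density exists when $\beta<1$.
\end{rem}

\section{Preliminaries: Feynman--Kac bounds and log-concavity}\label{s.prelim}

\subsection{Feynman--Kac bounds}
Let $f$ be smooth on an open set $O\subset\DD_n$ and let $F\in C_c^\infty(O)$. Expanding $\int|\nabla F-F\nabla f|^2dm_n\ge0$ and integrating by parts gives
\begin{equation}\label{e.super}
\int Q(f)F^2dm_n\le\cE_n(F),\qquad Q(f):=-L_nf-|\nabla f|^2 .
\end{equation}
The next lemma turns such inequalities into estimates on paths. It allows the domain to move with no regularity in time.

\begin{lem}\label{l.FK}
Let $Z$ be the stationary diffusion with generator $L_n$. Let $O\subset[0,T]\times\DD_n$ be relatively open, with sections $O_t$, and let $V:O\to\R$ be continuous. Suppose that
\[
\int V(t,\cdot)F^2dm_n\le\cE_n(F)+\Lambda\int F^2dm_n,\qquad F\in C_c^\infty(O_t),\ t\in[0,T].
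\]
Then for non-negative $F_0,F_1\in L^2(m_n)$
\[
\E\Big[F_0(Z(0))F_1(Z(T))e^{\int_0^TV(t,Z(t))dt};\ Z(t)\in O_t\text{ for all }t\Big]\le e^{\Lambda T}\|F_0\|_2\|F_1\|_2 .
\]
\end{lem}

\begin{proof}
By monotone convergence it suffices to consider paths whose graph lies in a fixed compact set $K\subset O$. Let $\varepsilon>0$. For a fine enough partition $(t_l)$ of $[0,T]$ there are open sets $U_l$, relatively compact in $O_{t_l}$, such that $z\in U_l$ and $V(t,z)\le V(t_l,z)+\varepsilon$ whenever $(t,z)\in K$ and $t\in[t_l,t_{l+1}]$. Consider the Feynman--Kac semigroup with the bounded potential $V(t_l,\cdot)$, killed outside $U_l$. It is self-adjoint, and $C_c^\infty(U_l)$ is a core for its form, so its norm at time $s$ is at most $e^{\Lambda s}$. The Markov property gives the claim with $\Lambda+\varepsilon$ in place of $\Lambda$.
\end{proof}

\subsection{Log-concavity and level repulsion}
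Monotonicity of the drift amounts to log-concavity of $m_N$. Log-concavity survives the removal of one factor of the Vandermonde determinant.

\begin{lem}\label{l.static}
Let $\beta>0$ and fix $i$.
\begin{enumerate}
\item[(a)] For all large $N$, the density of $X_i(0)-X_{i+1}(0)$ at $r>0$ is at most $C_ir^\beta$.
\item[(b)] The density of $(X_1(0),X_2(0))$ on $\DD_2$ has the form $(x_1-x_2)^\beta h_N(x_1,x_2)$. There is $a\in\R$ such that, near $(a,a)$, $h_N$ converges uniformly to a positive continuous function.
\end{enumerate}
\end{lem}

\begin{proof}
Delete the factor $(x_i-x_{i+1})^\beta$ from $\Psi_N^2$, and consider the result on the convex set where all the remaining differences are positive. This function is log-concave and symmetric in $x_i,x_{i+1}$. By Pr\'ekopa's theorem, integrating out the other variables gives a symmetric log-concave function $h_N$ on $\R^2$. Integrating once more, the gap has density $r^\beta\eta_N(r)$ with $\eta_N$ even and log-concave, hence non-increasing on $[0,\infty)$.

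By (F2) and (F3) there is $b>0$ such that the gap exceeds $2b$ with probability at least $\frac12$ for large $N$. We have $\eta_N(b)\le K:=(1+\beta)b^{-1-\beta}$. If $\eta_N(0)=MK$ with $M>1$, log-concavity gives $\eta_N(r)\le KM^{1-r/b}$ for $r\ge b$. Thus
\[
\frac12\le K\int_{2b}^\infty r^\beta M^{1-r/b}dr .
\]
This bounds $M$ and proves (a).

Now let $i=1$. By (a), the measure $h_N\,dx$ gives mass $O(r)$ to $\{|x_1-x_2|<r\}$, uniformly in $N$. Together with (F2), this shows that it converges weakly to a finite non-zero symmetric measure $\zeta$, and that $(x_1-x_2)^\beta\zeta$ on $\DD_2$ is the law of $(\cA_1(0),\cA_2(0))$. As a weak limit, $\zeta$ is log-concave \cite{Borell}. Its support is convex and contains a point off the diagonal together with its mirror image. If the support had empty interior, it would therefore lie on a line $x_1+x_2=\mathrm{const}$. Then $\cA_1(0)$ would be bounded below, contrary to (F3).

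So $\zeta$ has a log-concave density \cite{Borell}, which is positive and continuous in the interior of the support. This interior is convex and symmetric, so it meets the diagonal. Finally, weak convergence of log-concave densities to a log-concave density implies uniform convergence on compact sets of continuity points of the limit \cite{SHD}.
\end{proof}

\section{\emph{A priori} estimates uniform in the number of particles}\label{s.Hardy}

For $r>0$ put $e(r)=\frac1{1+r}$ and $d(r)=\frac1{r(1+r)}$. Write $e,d$ for the values at $r$ and $\tilde e,\tilde d$ for the values at $\tilde r$. We will use the elementary relations
\begin{equation}\label{e.elem}
\frac1r=d+e,\qquad e^2\le d,\qquad \frac{e^2}r=d-e^2,\qquad
\frac1{r\tilde r}\le d\tilde d+\frac32(d+\tilde d),
\end{equation}
\begin{equation}\label{e.dd}
-\frac{d-\tilde d}{r-\tilde r}=\frac1{r\tilde r}-e\tilde e\ge d\tilde d .
\end{equation}

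\subsection{Particles below a wall}

\begin{prop}\label{p.wall}
Let $\beta>0$, $n=N-k\ge1$, $B\ge\beta/4$ and $|y|\le N^{2/3}$. For every $F\in C_c^\infty(\{z\in\DD_n:z_1<y\})$
\[
\int\Big(\frac14\sum_j\frac1{(y-z_j)^2}+\frac\beta8G^2-Bv(y)\Big)F^2dm_n\le\cE_n(F)+C\int F^2dm_n,
\]
where $G=\sum_j(1+y-z_j)^{-2}$ and $C$ depends only on $\beta,k,B$.
\end{prop}

\begin{proof}
For $u>z_1$ let $\ell_u(z)=\sum_j\log(u-z_j)$ and $s_u(z)=\sum_j(u-z_j)^{-1}-q(u)$. Symmetrizing the interaction term gives
\[
L_n\ell_u=-\sum_j\frac1{(u-z_j)^2}-\beta\sum_{j<l}\frac1{(u-z_j)(u-z_l)}+\beta q(u)\sum_j\frac1{u-z_j}-\beta n\omega .
\]
Since $2N\omega=N^{2/3}$, completing the square yields
\begin{equation}\label{e.loop}
-L_n\ell_u=\frac\beta2\big(s_u^2-v(u)\big)+\Big(1-\frac\beta2\Big)\sum_j\frac1{(u-z_j)^2}-\beta k\omega .
\end{equation}
Put $r_j=y-z_j$, $e_j=e(r_j)$, $d_j=d(r_j)$, $D=\sum_jd_j$ and $s=s_{y+1}$. Then $G=\sum_je_j^2$, $s_y=s+\omega+D$ and $\partial_js=e_j^2$. Differentiating \eqref{e.loop} in $u$ at $u=y+1$ gives
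\begin{equation}\label{e.loop2}
-L_ns=-\beta s(G+\omega)-\frac\beta2v'(y+1)-(2-\beta)\sum_je_j^3 .
\end{equation}

Let $A=2B/\beta-\frac12\ge0$ and $b=2A/\beta+\frac32$. We apply \eqref{e.super} to
\[
f=\frac12\ell_y+A\ell_{y+1}-\frac\beta4(s-b)^2 .
\]
The last term is there to cancel the product $sD$ contained in $s_y^2$. Write $\lambda=\frac\beta2(b-s)$. This term contributes $-\lambda L_ns+\frac\beta2|\nabla s|^2$ to $-L_nf$. Hence \eqref{e.loop} and \eqref{e.loop2} give
\begin{align*}
-L_nf\ge{}&\frac\beta4(s+\omega+D)^2+\Big(\frac12-\frac\beta4\Big)\sum_jr_j^{-2}-Bv(y)\\
&-\beta\lambda s(G+\omega)-C(1+|\lambda|)(1+G).
\end{align*}
By \eqref{e.elem},
\[
|\nabla f|^2=\sum_j\Big(\frac1{2r_j}+Ae_j-\lambda e_j^2\Big)^2
\le\frac14\sum_jr_j^{-2}+AD-\lambda(D-G)+(A+|\lambda|)^2G .
\]
We subtract and use $-\beta\lambda s=2\lambda^2-\beta b\lambda$ to obtain
\begin{align*}
Q(f)\ge{}&\frac14\sum_jr_j^{-2}-Bv(y)\\
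&+\frac\beta4\Big(D^2-\sum_jr_j^{-2}\Big)+\Big[\frac\beta2(s+\omega)+\lambda-A\Big]D\\
&+\frac\beta4(s+\omega)^2+\lambda^2G-C(1+|\lambda|)(1+G).
\end{align*}
The square bracket equals $\frac\beta2(b+\omega)-A\ge\frac{3\beta}4$, and $\sum_jr_j^{-2}\le\sum_jd_j^2+3D$ by \eqref{e.elem}. So the second line is at least
\[
\frac\beta4\sum_{j\ne l}d_jd_l\ge\frac\beta4\sum_{j\ne l}e_j^2e_l^2\ge\frac\beta4(G^2-G).
\]
Since $\frac\beta4(s+\omega)^2\ge\lambda^2/(2\beta)-C$, the third line is at least $-C(1+G)$. The two lines together are at least $\frac\beta8G^2-C$.
\end{proof}

\subsection{Interaction energy of the top particles}

\begin{prop}\label{p.pair}
Let $\beta>1$ and $N\ge k+2$. For every $F\in C_c^\infty(\{x\in\DD_N:x_1<N^{2/3}\})$
\[
\frac{(\beta-1)^2}2\int J_kF^2dm_N\le\cE_N(F)+C\int F^2dm_N .
\]
\end{prop}

\begin{proof}
Let $m=k+1$. The extra particle will absorb the error terms. Below $i,i'$ range over $1,\dots,m$ and $j,j'$ over $m+1,\dots,N$. Put $r_{ij}=x_i-x_j$, $d_{ij}=d(r_{ij})$, $e_{ij}=e(r_{ij})$, and
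\begin{gather*}
D_i=\sum_jd_{ij},\qquad E_i=\sum_je_{ij},\qquad S_i=D_i+E_i,\qquad P_i=\sum_{i'\ne i}\frac1{x_i-x_{i'}},\\
I=\sum_{i<i'}\frac1{(x_i-x_{i'})^2},\qquad H=\sum_{i,j}d_{ij}^2,\qquad M=\sum_{i<i'}\sum_jd_{ij}d_{i'j}.
\end{gather*}
We have $D_i\le D_m$, $\sum_iP_i=0$ and $\sum_iP_i^2=2I$. Symmetrization in $i,i'$, with \eqref{e.elem} and \eqref{e.dd}, gives
\begin{equation}\label{e.sym}
-M-CD_m\le\sum_iP_iS_i\le\sum_iP_iD_i\le-M .
\end{equation}
Consider
\[
f=\sum_{i<i'}\log(x_i-x_{i'})+\sum_{i,j}\log\frac{r_{ij}}{1+r_{ij}}+\omega\sum_ix_i ,
\]
so that $\partial_if=P_i+D_i+\omega$ and $\partial_jf=-\sum_id_{ij}$. Using \eqref{e.sym} and $d'=-d^2-2de$, we get
\begin{equation}\label{e.grad}
|\nabla f|^2\le2I+\sum_iD_i^2+H+C(1+D_m),\qquad \Delta f\ge-2I-2H-CD_m .
\end{equation}

The first-order part of $L_Nf$ is $\beta$ times the sum of four terms. The repulsion acting on the top $m$ particles contributes
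\[
\sum_i(P_i+S_i)(P_i+D_i+\omega)\ge2I-2M+\sum_iS_iD_i+\omega\sum_iS_i-CD_m .
\]
The repulsion exerted by these particles on the others contributes
\[
\sum_j\Big(\sum_i\frac1{r_{ij}}\Big)\Big(\sum_id_{ij}\Big)\ge H+2M .
\]
By \eqref{e.dd}, the repulsion among the lower particles contributes
\[
-\sum_i\sum_{j<j'}\Big(\frac1{r_{ij}r_{ij'}}-e_{ij}e_{ij'}\Big)\ge-\frac12\sum_i(S_i^2-E_i^2)+\frac H2 .
\]
The external field contributes
\[
-\omega\binom m2-\omega\sum_iE_i-\omega\sum_iq(x_i)\ge-\omega\sum_iS_i-C,
\]
because $x_i<N^{2/3}$. Since $S_iD_i-\frac12(S_i^2-E_i^2)=\frac12D_i^2$, adding these bounds and using \eqref{e.grad} gives
\[
L_Nf\ge2(\beta-1)I+\frac\beta2\sum_iD_i^2+\Big(\frac{3\beta}2-2\Big)H-C(1+D_m).
\]
With $\gamma=(\beta-1)/2>0$ it follows that
\[
Q(-\gamma f)=\gamma L_Nf-\gamma^2|\nabla f|^2\ge2\gamma^2(I+H)+\frac\gamma2\sum_i\Big(D_i^2-\sum_jd_{ij}^2\Big)-C(1+D_m).
\]
Each summand in the sum over $i$ is non-negative. Also $J_k\le I+H-\sum_jd_{mj}^2+3kD_m$ by \eqref{e.elem}. Therefore
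\[
Q(-\gamma f)\ge2\gamma^2J_k+\min\{2\gamma^2,\gamma/2\}D_m^2-C(1+D_m)\ge2\gamma^2J_k-C,
\]
and \eqref{e.super} completes the proof.
\end{proof}

\section{Uniform estimates of Girsanov densities}\label{s.Girsanov}

In this section $\beta\ge1$ and $N\ge k+2$.

\subsection{Localization and the Girsanov transform}
Let $\widehat X=(X_i-X_i(0))_{i\le k}$ on $[0,T]$, and define the stopping times
\[
\tau_N=\inf\Big\{t\ge0:\max_{i\le k}|X_i(t)|\ge N^{2/3}\Big\},\quad
\sigma_\delta=\inf\Big\{t\ge0:\min_{i\le k}(X_i-X_{i+1})(t)\le\delta\Big\}.
\]
By (F2), $\PP(\tau_N\le T)\to0$ as $N\to\infty$.

\begin{prop}\label{p.density}
For every Borel function $\Phi\ge0$ on path space,
\begin{equation}\label{e.tilt}
\E\Big[\Phi(\widehat X)\exp\int_0^T\Big(c_\beta J_k+\frac\beta8G_k^2\Big)(X(t))\,dt;\ \tau_N>T\Big]\le e^{CT}\int\Phi\,d\mu_{k,T}.
\end{equation}
If $k=1$ and $\beta\ge\beta_*$, then
\begin{equation}\label{e.top}
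\E\big[\Phi(\widehat X);\ \tau_N>T\big]\le e^{CT}\int\Phi\,d\mu_{1,T}.
\end{equation}
\end{prop}

\begin{proof}
The drift of $L_n$ is $2\nabla\log\Psi_n$. Apply Girsanov's theorem and It\^o's formula up to the exit time from a compact subset of $\DD_n$, and exhaust $\DD_n$ using (F1). This shows that the stationary $n$-particle process has the density
\begin{equation}\label{e.Gir}
\Psi_n(x(0))\Psi_n(x(T))\exp\Big(-\int_0^T\frac{\Delta\Psi_n}{\Psi_n}(x(t))dt\Big)\one\{x(t)\in\DD_n\text{ for all }t\}
\end{equation}
with respect to $\WW_n$. Direct differentiation gives
\[
\frac{\Delta\Psi_n}{\Psi_n}=c_\beta\sum_{i<j}\frac1{(x_i-x_j)^2}+\frac{\beta^2}4\sum_iq(x_i)^2-\frac{\beta\omega n}2-\frac{\beta^2\omega n(n-1)}4 .
\]
Now let $n=N-k$ and write $x=(y,z)\in\R^k\times\R^n$. Then
\begin{equation}\label{e.U}
U(y,z):=\frac{\Delta\Psi_N}{\Psi_N}(y,z)-\frac{\Delta\Psi_n}{\Psi_n}(z)=c_\beta J_k(y,z)+\frac{\beta^2}4\sum_{i\le k}v(y_i)+\kappa\omega,
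\end{equation}
where $\kappa=\beta^2k(k+1)/4-\beta k/2$. Put $\psi_y(z)=\Psi_N(y,z)/\Psi_n(z)$, and note that $\pi_N(y):=\|\psi_y\|_{L^2(m_n)}^2$ is a probability density on $\R^k$.

Let $Z$ be the stationary $n$-particle process, and let $Y=(X_1,\dots,X_k)$. Fix a continuous function $U_0$ on $\DD_N$. By \eqref{e.Gir}, the law of $Y$ under the measure $\exp(\int_0^TU_0(X(t))dt)\,\PP$ has a density with respect to $\WW_k$. At a strictly ordered path $g$ it equals
\[
\varrho(g)=\E\Big[\psi_{g(0)}(Z(0))\,\psi_{g(T)}(Z(T))\,e^{\int_0^T(U_0-U)(g(t),Z(t))dt};\ Z_1<g_k\text{ on }[0,T]\Big],
\]
and it vanishes at other paths. Suppose that $|g_i(t)|<N^{2/3}$ for all $i$ and $t$.

For \eqref{e.tilt} take $U_0=c_\beta J_k+\frac\beta8G_k^2$. Since $v$ is increasing in this range,
\[
U_0-U\le\frac\beta8G_k^2-\frac{k\beta^2}4v(y_k)+C .
\]
For \eqref{e.top} take $U_0=0$. Here $c_\beta\ge-\frac14$, so
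\[
U_0-U\le\frac14\sum_j(y_1-z_j)^{-2}-\frac{\beta^2}4v(y_1)+C .
\]
In both cases Proposition~\ref{p.wall}, with $B=k\beta^2/4$ and the wall at $g_k(t)$, verifies the hypothesis of Lemma~\ref{l.FK}. Hence
\[
\varrho(g)\le e^{CT}\sqrt{\pi_N(g(0))\,\pi_N(g(T))}.
\]
Write $g=y+f$ with $f(0)=0$, so that $\WW_k(dg)=dy\,\mu_{k,T}(df)$. Both claims follow, because $\int\sqrt{\pi_N(y)\pi_N(y+f(T))}\,dy\le1$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{l.stop}
For $0<\delta<\frac12$,
\begin{equation}\label{e.sigma}
\limsup_{N\to\infty}\PP(\sigma_\delta\le T)\le C\Big(\frac{1+T}{\log(1/\delta)}\Big)^{1/2}.
\end{equation}
Moreover, the random variables $\int_0^TG_k(X(t))^2dt$ are tight as $N\to\infty$.
\end{lem}

\begin{proof}
For a bounded Lipschitz function $F$, the maximal inequality for stationary reversible processes \cite{KV} states that
\[
\PP\Big(\max_{[0,T]}|F(X)|\ge1\Big)\le3\big(\|F\|_2^2+T\cE_N(F)\big)^{1/2}.
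\]
Take $F=\varphi(x_i-x_{i+1})$, where $\varphi=1$ on $[0,\delta]$, $\varphi=0$ on $[\sqrt\delta,\infty)$, and $\varphi$ is affine in $\log r$ in between. By Lemma~\ref{l.static}(a) and $\beta\ge1$, we have $\|F\|_2^2\le C\delta$ and
\[
\cE_N(F)\le\frac C{\log^2\delta}\int_\delta^{\sqrt\delta}r^{\beta-2}dr\le\frac C{\log(1/\delta)} .
\]
Summing over $i\le k$ proves \eqref{e.sigma}.

Before time $\sigma_\delta$ we have $J_k\le k^2\delta^{-2}+k(1+\delta^{-1})^2G_k$, and so $c_\beta J_k+\frac\beta8G_k^2\ge\frac\beta{16}G_k^2-C_\delta$. By \eqref{e.tilt} with $\Phi=1$,
\[
\PP\Big(\int_0^TG_k(X(t))^2dt>K\Big)\le e^{C_\delta T-\beta K/16}+\PP(\sigma_\delta\wedge\tau_N\le T).
\]
Choose first $\delta$ small and then $K$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{t.Gibbs}}
By \eqref{e.sigma}, (F2) and stationarity, the curves of $\cA$ never meet. By Skorokhod's theorem we may assume that $X_i^N\to\cA_i$ a.s., locally uniformly, for every $i$. Lemma~\ref{l.stop} and Fatou's lemma give $\int_0^TG_k(\cA(t))^2dt<\infty$ a.s. Hence the integral in \eqref{e.weight} converges whenever $g_1>\dots>g_k>\cA_{k+1}$ on $[0,T]$.

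Let $Y^N$ and $Y$ be the top $k$ curves of $X^N$ and $\cA$ on $[0,T]$. Take $k$ independent Brownian bridges from $0$ to $0$, independent of everything else. Add them to the affine interpolations of the endpoints of $Y^N$ and of $Y$, and call the results $\widetilde Y^N$ and $\widetilde Y$. Define $w_N$ as in \eqref{e.weight}, with $X^N$ in place of $\cA$ and $v(g_i)$ in place of $g_i$ in the last sum. By \eqref{e.Gir}, \eqref{e.U} and the Markov property, $X^N$ has the asserted Gibbs property with weight $w_N$. Therefore, with
\[
R_N=\min\big\{1,\,w_N(\widetilde Y^N)/w_N(Y^N)\big\},
\]
we have
\begin{equation}\label{e.swap}
\E\big[\Phi(Y^N,\widetilde Y^N)\,\Xi(X^N)R_N\big]=\E\big[\Phi(\widetilde Y^N,Y^N)\,\Xi(X^N)R_N\big].
\end{equation}
Here $\Phi$ is bounded and continuous, and $\Xi$ is a bounded continuous function of finitely many values $X^N_i(t)$ with $(i,t)\notin\{1,\dots,k\}\times(0,T)$.

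We claim that $R_N\to R:=\min\{1,w(\widetilde Y)/w(Y)\}$ in probability. A Brownian bridge whose endpoints lie strictly above a given continuous curve a.s.\ does not touch the curve without crossing it. Thus a.s.\ either two neighbors among $\widetilde Y_1,\dots,\widetilde Y_k,\cA_{k+1}$ cross, or these curves are strictly ordered. In the first case $R_N=R=0$ for large $N$. In the second case each individual term of $\log w_N(\widetilde Y^N)-\log w_N(Y^N)$ converges. To control the sum, let $e_j=(1+X_k^N-X_j^N)^{-1}$, which decreases in $j$. There is a finite random $K$ such that for all large $N$, all $i\le k$ and all $M>k$,
\[
\sum_{j>M}\Big|\frac1{(\widetilde Y_i^N-X_j^N)^2}-\frac1{(Y_i^N-X_j^N)^2}\Big|\le K\sum_{j>M}e_j^3\le\frac{K\,G_k(X^N)^{3/2}}{\sqrt{M-k}}
\]
on $[0,T]$. The same bound holds for $\cA$, so the claim follows from Lemma~\ref{l.stop}.

Hence \eqref{e.swap} holds in the limit. Let $\Pi$ be the conditional law of $Y$ in the statement of the theorem, and let $\mathbb B$ be the law of the bridges. We have shown that a.s.\ the measure
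\[
\min\{1,w(\tilde g)/w(g)\}\,\Pi(dg)\,\mathbb B(d\tilde g)
\]
is symmetric in $(g,\tilde g)$. Multiplying by $\max\{w(g),w(\tilde g)\}$, we see that $\Pi\otimes(w\mathbb B)$ is symmetric. Since $w\mathbb B$ is $\sigma$-finite and non-zero, it is a finite multiple of $\Pi$. \qed

\subsection{Equivalence and upper bounds in Theorems~\ref{t.joint} and \ref{t.top}}
Apply Theorem~\ref{t.Gibbs} on $[-1,T+1]$, which is possible by stationarity. The conditional law of the top $k$ curves on $[0,T]$ is then equivalent to the restriction of $\WW_k$ to $\{g_1>\dots>g_k>\cA_{k+1}\}$. For each continuous $f$ with $f(0)=0$, the points $y$ for which $y+f$ lies in this set form a non-empty open subset of $\R^k$. Fubini's theorem gives Theorem~\ref{t.joint}(i).

Now let $\Phi\ge0$ be bounded and continuous, so that $\E[\Phi(\widehat X);\tau_N>T]\to\int\Phi\,d\nu_{k,T}$. If $\beta\ge2$, the exponential in \eqref{e.tilt} is at least $1$, which proves Theorem~\ref{t.joint}(ii). Likewise \eqref{e.top} gives the upper bound in Theorem~\ref{t.top}.

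The bound in Theorem~\ref{t.joint}(iii) is trivial for $\beta=1$. For $1<\beta<2$ let $p=p_\beta$, let $p'$ be the conjugate exponent, and put $\mathcal J=\int_0^TJ_k(X(t))dt$. Note that $(p-1)|c_\beta|=(\beta-1)^2/2$. H\"older's inequality gives
\[
\E[\Phi(\widehat X);\tau_N>T]\le\E\big[\Phi(\widehat X)^{p'}e^{c_\beta\mathcal J};\tau_N>T\big]^{1/p'}\,\E\big[e^{(\beta-1)^2\mathcal J/2};\tau_N>T\big]^{1/p}.
\]
We bound the first factor by \eqref{e.tilt}. For the second we use Proposition~\ref{p.pair} and Lemma~\ref{l.FK} with $F_0=F_1=1$. In the limit,
\[
\int\Phi\,d\nu_{k,T}\le e^{CT}\|\Phi\|_{L^{p'}(\mu_{k,T})},
\]
and duality gives $\|\rho_{k,T}\|_{L^p}\le e^{CT}$. \qed

\section{Lower estimates and sharpness of the thresholds}\label{s.sharp}

Absolute continuity and $L^p$ bounds pass to marginals. So it suffices to prove the negative statements in Theorem~\ref{t.joint} for $k=2$.

\subsection{A pathwise comparison and proof of Theorem~\ref{t.joint}(iv)}
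Let $\beta<1$. The gap $\Gamma=X_1-X_2$ satisfies
\[
d\Gamma=2\,dB+\Big(\frac{2\beta}\Gamma-\beta\omega\Gamma-\beta\sum_{j\ge3}\frac\Gamma{(X_1-X_j)(X_2-X_j)}\Big)dt
\]
for a standard Brownian motion $B$. Let $R\ge0$ solve $dR=2\,dB+2\beta R^{-1}dt$ with $R(0)=\Gamma(0)$, so that $R/2$ is a Bessel process of dimension $1+\beta<2$. The difference $\Gamma-R$ is absolutely continuous, and its derivative is a.e.\ non-positive where $\Gamma>R$. Hence $\Gamma\le R$.

Since $\Gamma(0)$ is tight, $R$ has a zero in each of $[0,T/3]$ and $[2T/3,T]$ with probability bounded below uniformly in $N$. The same is then true of $\Gamma$, and of $\cA_1-\cA_2$ because the event is closed. On this event $\cA_1-\cA_2$ attains its minimum over $[0,T]$ at two different times. This property depends only on increments and has $\mu_{2,T}$-measure zero. \qed

\subsection{Confinement at small scales}
Let $r=x_1-x_2$ on $\overline{\DD}_2$. With $a$ as in Lemma~\ref{l.static}(b), put $\xi^\varepsilon=\varepsilon^{-1}(\cA_1-a,\cA_2-a)$.

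\begin{lem}\label{l.lower}
Let $\beta>0$. Let $V$ be bounded and continuous on $\overline{\DD}_2$, and let $F\not\equiv0$ be Lipschitz with compact support $K\subset\overline{\DD}_2$. Then
\[
\liminf_{\varepsilon\to0}\varepsilon^2\log\E\Big[e^{\varepsilon^{-2}\int_0^TV(\xi^\varepsilon(t))dt};\ \xi^\varepsilon\in K\text{ on }[0,T]\Big]
\ge T\,\frac{\int_{\DD_2}(VF^2-|\nabla F|^2)r^\beta dx}{\int_{\DD_2}F^2r^\beta dx}.
\]
\end{lem}

\begin{proof}
Let $F_\varepsilon$ and $V_\varepsilon$ be the functions on $\overline{\DD}_N$ obtained by evaluating $F$ and $\varepsilon^{-2}V$ at $\varepsilon^{-1}(x_1-a,x_2-a)$. Let $(\mathcal T_t)$ be the Feynman--Kac semigroup of $X$ with potential $V_\varepsilon$, killed outside $\{F_\varepsilon\ne0\}$. The function $F_\varepsilon$ is in its form domain. Jensen's inequality for the spectral measure gives
\begin{align*}
\|F\|_\infty^2\,\E\big[e^{\int_0^TV_\varepsilon(X(t))dt};\ &F_\varepsilon(X)\ne0\text{ on }[0,T]\big]\ge\langle F_\varepsilon,\mathcal T_TF_\varepsilon\rangle\\
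&\ge\|F_\varepsilon\|_2^2\exp\Big(T\,\frac{\int V_\varepsilon F_\varepsilon^2dm_N-\cE_N(F_\varepsilon)}{\|F_\varepsilon\|_2^2}\Big).
\end{align*}
Replace the event on the left by the larger closed event that the rescaled pair stays in $K$. For small fixed $\varepsilon$ let $N\to\infty$, using (F2) on the left and Lemma~\ref{l.static}(b) on the right. Then change variables and let $\varepsilon\to0$. The limit of $h_N$ is positive and continuous at $(a,a)$, so it cancels from the quotient, and the prefactor is of order $\varepsilon^{2+\beta}$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t.joint}(iii)}
Let $1\le\beta<2$ and $p_\beta<p<\infty$. Then $\theta:=1/(2p')>(\beta-1)^2/2$. The best constant in Hardy's inequality with weight $r^\beta$ is $(\beta-1)^2/4$, so there is $\varphi\in C_c^\infty(0,\infty)$ with
\[
2\int(\varphi')^2r^\beta dr<\theta\int\varphi^2r^{\beta-2}dr .
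\]
After dilating $\varphi$ we may replace $r^{\beta-2}$ by $r^\beta(1+r)^{-2}$. Let $F=\varphi(r)\chi(x_1+x_2)$ for a sufficiently wide bump function $\chi$, and let $V=\theta(1+r)^{-2}$. The right-hand side in Lemma~\ref{l.lower} is then positive.

Choose $L$ with $\operatorname{supp}\varphi\subset(0,L]$. For a path $f$ put $u=f_1-f_2$ and
\[
\Phi_\varepsilon(f)=\exp\Big(\theta\int_0^T\frac{dt}{(u(t)-\min u+\varepsilon)^2}\Big)\one\{\osc u\le L\varepsilon\}.
\]
For the increments of $\cA$ we have $u-\min u\le\cA_1-\cA_2$. So Lemma~\ref{l.lower} gives $\int\Phi_\varepsilon\,d\nu_{2,T}\to\infty$ as $\varepsilon\to0$.

Under $\mu_{2,T}$ the process $u$ has generator $2\partial^2$. If $\osc u\le L\varepsilon$, then $\min u$ lies in the interval $(-(l+1)\varepsilon/2,-l\varepsilon/2]$ for some integer $0\le l\le2L$. On this event $R=u+(l+2)\varepsilon/2$ satisfies $\varepsilon/2<R\le u-\min u+\varepsilon$. The process $\sqrt{R(t)}\exp(\frac12\int_0^tR^{-2}ds)$, stopped when $R=\varepsilon/2$, is a non-negative local martingale. Since $\theta p'=\frac12$, it follows that
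\[
\int\Phi_\varepsilon^{p'}d\mu_{2,T}\le\sum_{0\le l\le2L}\sqrt{l+2}
\]
for every $\varepsilon$. By H\"older's inequality, $\rho_{2,T}\notin L^p$. \qed

\subsection{End of the proof of Theorem~\ref{t.top}}
The classical small ball estimate for the range of Brownian motion gives $\varepsilon^2\log\mu_{1,T}(\osc f\le\varepsilon)\to-\pi^2T$. So \eqref{e.ball} rules out a bounded density. By Lemma~\ref{l.lower} with $V=0$, to prove \eqref{e.ball} it is enough to find a Lipschitz function $F$ with compact support in $\overline{\DD}_2\cap\{0\le x_1\le1\}$ such that
\[
\mathcal R(F):=\int_{\DD_2}\big(|\nabla F|^2-\pi^2F^2\big)r^\beta dx<0 .
\]
In both cases below $F$ is set to zero for $x_1\notin[0,1]$.

Suppose first that $1\le\beta<\beta_*$, so that $c_\beta<-\frac14$. Choose $\varphi\in C_c^\infty(0,\infty)$ with $\int((\varphi')^2+c_\beta s^{-2}\varphi^2)ds<0$. Let $F=r^{-\beta/2}\widetilde F$, where $\widetilde F=\sin(\pi x_1)\varphi(-x_2/L)$. Since $\Delta r^{\beta/2}=c_\beta r^{\beta/2-2}$, integration by parts gives
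\[
L\,\mathcal R(F)=L\int\Big(|\nabla\widetilde F|^2+\Big(\frac{c_\beta}{r^2}-\pi^2\Big)\widetilde F^2\Big)dx
\xrightarrow[L\to\infty]{}\frac12\int\Big((\varphi')^2+\frac{c_\beta}{s^2}\varphi^2\Big)ds<0 .
\]

Now suppose that $\beta<1$. In the coordinates $y=x_1$ and $r$ we have $|\nabla F|^2=(\partial_yF+\partial_rF)^2+(\partial_rF)^2$. Let $\varphi$ be smooth with $\varphi=1$ on $[0,1]$ and $\varphi=0$ on $[2,\infty)$. Let $\chi\in C_c^\infty(0,1)$ be non-negative and not identically zero. For $L\ge1$ and $\eta>0$ take
\[
F=\sin(\pi y)\varphi(r/L)+\eta\sin(2\pi y)\chi(r).
\]
Using $\int_0^1\cos(\pi y)\sin(2\pi y)dy=\frac4{3\pi}$, we find
\[
\mathcal R(F)=L^{\beta-1}\int(\varphi')^2r^\beta dr-\frac{8\beta\eta}3\int\chi\,r^{\beta-1}dr+\eta^2\,\mathcal R\big(\sin(2\pi y)\chi(r)\big).
\]
This is negative if we first take $\eta$ small and then $L$ large. \qed

\begin{thebibliography}{99}

\bibitem{ASZ} L.~Ambrosio, G.~Savar\'e, and L.~Zambotti, \emph{Existence and stability for Fokker--Planck equations with log-concave reference measure}, Probab. Theory Related Fields \textbf{145} (2009), 517--564.

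\bibitem{Borell} C.~Borell, \emph{Convex measures on locally convex spaces}, Ark. Mat. \textbf{12} (1974), 239--252.

\bibitem{CHH} J.~Calvert, A.~Hammond, and M.~Hegde, \emph{Brownian structure in the KPZ fixed point}, Ast\'erisque \textbf{441} (2023).

\bibitem{CL} E.~C\'epa and D.~L\'epingle, \emph{Diffusing particles with electrostatic repulsion}, Probab. Theory Related Fields \textbf{107} (1997), 429--449.

\bibitem{CH} I.~Corwin and A.~Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. \textbf{195} (2014), 441--508.

\bibitem{D} D.~Dauvergne, \emph{Wiener densities for the Airy line ensemble}, arXiv:2302.00097.

\bibitem{GRT} M.~Gordina, M.~R\"ockner, and A.~Teplyaev, \emph{Ornstein--Uhlenbeck processes with singular drifts: integral estimates and Girsanov densities}, arXiv:1801.00761.

\bibitem{GXZ} V.~Gorin, J.~Xu, and L.~Zhang, \emph{Airy$_\beta$ line ensemble and its Laplace transform}, arXiv:2411.10829.

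\bibitem{HHLT} M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof, A.~Laptev, and J.~Tidblom, \emph{Many-particle Hardy inequalities}, J. Lond. Math. Soc. (2) \textbf{77} (2008), 99--114.

\bibitem{HZ} J.~Huang and L.~Zhang, \emph{A convergence framework for Airy$_\beta$ line ensemble via pole evolution}, arXiv:2411.10586.

\bibitem{KV} C.~Kipnis and S.~R.~S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. \textbf{104} (1986), 1--19.

\bibitem{Landon} B.~Landon, \emph{Edge scaling limit of Dyson Brownian motion at equilibrium for general $\beta\ge1$}, arXiv:2009.11176.

\bibitem{OT} H.~Osada and H.~Tanemura, \emph{Infinite-dimensional stochastic differential equations arising from Airy random point fields}, arXiv:1408.0632.

\bibitem{RRV} J.~Ram\'{\i}rez, B.~Rider, and B.~Vir\'ag, \emph{Beta ensembles, stochastic Airy spectrum, and a diffusion}, J. Amer. Math. Soc. \textbf{24} (2011), 919--944.

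\bibitem{SV} S.~Sarkar and B.~Vir\'ag, \emph{Brownian absolute continuity of the KPZ fixed point with arbitrary initial condition}, arXiv:2002.08496.

\bibitem{SHD} D.~Schuhmacher, A.~H\"usler, and L.~D\"umbgen, \emph{Multivariate log-concave distributions as a nearly parametric model}, Stat. Risk Model. \textbf{28} (2011), 277--295.

\bibitem{Spohn} H.~Spohn, \emph{Interacting Brownian particles: a study of Dyson's model}, Hydrodynamic behavior and interacting particle systems, IMA Vol. Math. Appl., vol.~9, Springer, 1987, pp.~151--179.

\bibitem{TS} P.~Tassopoulos and S.~Sarkar, \emph{Quantitative Brownian regularity of the KPZ fixed point with arbitrary initial data}, arXiv:2509.19415.

\bibitem{Wu} X.~Wu, \emph{Applications of optimal transport to Dyson Brownian motions and beyond}, arXiv:2412.17389.

\end{thebibliography}

\end{document}
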